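\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}

\begin{document}

\title[The Iwaniec--Sarnak bound for division algebras]{The Iwaniec--Sarnak bound for division algebras of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the compact quotient of $SL_n(\RR)/SO_n$ attached to a maximal order in a division algebra of degree $n$ over $\QQ$. We show that $L^2$-normalized Hecke--Maa{\ss} forms on $X$ with eigenvalue $\lambda\geq 1$ satisfy $\|\phi\|_\infty\ll\lambda^{\frac{n(n-1)}{8}(1-\frac{1}{4n-2})+\eps}$. For $n=2$ this is the exponent $5/24$ of Iwaniec and Sarnak. The saving over the local bound grows linearly with $n$. A density theorem and a large sieve inequality, valid at every point of $X$, are also obtained.
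\end{abstract}

\maketitle

\section{Introduction}

A compact arithmetic quotient $X=\Gamma\backslash\fh$ has no cusps, and so there is no Kuznetsov formula for its spectrum. What remains is the pre-trace formula
\begin{equation}\label{pre}
\sum_j h(\mu_j)\,\tau_j\,\phi_j(x)\overline{\phi_j(y)}=\frac12\sum_{\gamma\in\mathcal H}k(\gamma x,y),
\end{equation}
where
\begin{itemize}
\item $\{\phi_j\}$ is an orthonormal basis of Hecke--Maa{\ss} forms, with spectral parameters $\mu_j$;
\item $\mathcal H$ is a finite union of double cosets of $\Gamma\ni -1$, and $\tau_j$ is the eigenvalue of $\phi_j$ under the operator $\phi\mapsto\sum_{\gamma\in\Gamma\backslash\mathcal H}\phi(\gamma\,\cdot)$;
\item $k$ is a smooth point pair invariant of compact support on the symmetric space $\fh$, and $h$ is its spherical transform.
\end{itemize}
For $x=y=z$ the weights $|\phi_j(z)|^2$ take the place of the harmonic weights. Blomer \cite{Bl1} drew a density theorem and a large sieve from the $GL(3)$ Kuznetsov formula by estimating its arithmetic side for Hecke operators of large index. We carry out such an analysis for \eqref{pre} in every rank. Its main application is the sup-norm problem, which asks how large a single weight can be.\\

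Let $B$ be a central division algebra of degree $n\geq2$ over $\QQ$, and fix an isomorphism $B\otimes\RR\cong M_n(\RR)$, which we assume to exist. Let $\Delta$ be the product of the primes where $B$ is not split, let $\OO\subseteq B$ be a maximal order, and put
$$\Gamma=\OO^\times,\qquad \fh=GL_n(\RR)/\RR^\times O_n\cong SL_n(\RR)/SO_n,\qquad X=\Gamma\backslash\fh .$$
Throughout we write
$$N=\frac{n(n-1)}2,\qquad d=\dim\fh=N+n-1 .$$
A Hecke--Maa{\ss} form is a joint eigenfunction on $X$ of the invariant differential operators and of the Hecke operators at the primes $p\nmid\Delta$. Its spectral parameter $\mu=(\mu^{(1)},\dots,\mu^{(n)})\in\mathbb C^n$ has coordinate sum zero and is normalized to be real in the tempered case. By unitarity, $\Im\mu$ is bounded and $\bar\mu$ is a permutation of $\mu$. The Laplace eigenvalue $\lambda$ satisfies $1+\lambda\asymp1+\|\mu\|^2$. For $\|\phi\|_2=1$, Sarnak's local bound \cite{Sa} states that
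\begin{equation}\label{local}
\|\phi\|_\infty\ll D(\mu)^{1/2}\ll(1+\lambda)^{n(n-1)/8},\qquad D(\mu)=\prod_{i<j}\bigl(1+|\mu^{(i)}-\mu^{(j)}|\bigr).
\end{equation}

For $n=2$, Iwaniec and Sarnak \cite{IS} lowered the exponent from $1/4$ to $5/24+\eps$. For general $n$, some power saving was obtained by Blomer and Maga \cite{BM} on compact subsets of $SL_n(\mathbb Z)\backslash\fh$, and by Marshall \cite{Ma2} for a class of groups that includes ours. See \cite{BHMM} for non-spherical forms. Explicit savings are due to Holowinsky, Nowland, Ricotta and Royer \cite{HNRR} for $SL_3(\mathbb Z)$, to Gillman \cite{Gi} for $SL_n(\mathbb Z)$, and to Toma \cite{To} for division algebras of prime degree. In the last two papers the saving tends to zero as $n$ grows. We prove the full analogue of the Iwaniec--Sarnak bound.

\begin{theorem}\label{thm1}
Let $\phi$ be an $L^2$-normalized Hecke--Maa{\ss} form on $X$ with Laplace eigenvalue $\lambda$. For every $\eps>0$,
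$$\|\phi\|_\infty\ll_{X,\eps}(1+\lambda)^{\frac{n(n-1)}{8}\left(1-\frac1{4n-2}\right)+\eps}.$$
\end{theorem}

For $n=2,3,4$ the exponents are $5/24$, $27/40$, $39/28$, against $1/4$, $3/4$, $3/2$ in \eqref{local}. In general the saving exceeds $(n-1)/32$. We do not assume that $\phi$ is tempered at any place, or that $\mu$ is away from the walls. The exponent is the one that the amplifier of \cite{IS} gives if the Hecke translates of a point are perfectly equidistributed and the right hand side of \eqref{pre} is estimated by absolute values; see Remark 2. Near the walls the following bound can be stronger.

\begin{theorem}\label{thm2}
If $\phi$ is as in Theorem \ref{thm1} and has spectral parameter $\mu$, then
$$\|\phi\|_\infty\ll_X D(\mu)^{\frac12-\frac1{105n}}.$$
\end{theorem}

Let $A_j(m)$ be the normalized Hecke eigenvalues of $\phi_j$. Let $\|\alpha_j(p)\|$ be the largest absolute value of its Satake parameters at $p$. The next result is a counterpart of \cite[Theorems 2 and 3]{Bl1} that holds at each point of $X$.

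\begin{theorem}\label{thm3}
Let $T\geq2$ and $\eps>0$. The following bounds hold uniformly in $z\in X$.

{\rm(a)} For $\sigma\geq0$ and a prime $p\nmid\Delta$,
$$\sum_{\substack{\|\mu_j\|\leq T\\ \|\alpha_j(p)\|\geq p^\sigma}}|\phi_j(z)|^2\ll_{X,p,\eps}T^{d-n\sigma+\eps}.$$

{\rm(b)} For $1\leq M\leq T^{n/2}$ and complex numbers $|x_m|\leq1$,
$$\sum_{\|\mu_j\|\leq T}|\phi_j(z)|^2\Bigl|\sum_{\substack{m\leq M\\ (m,\Delta)=1}}x_mA_j(m)\Bigr|^2\ll_{X,\eps}T^{d+\eps}M .$$
\end{theorem}

Part (a) falls slightly short of the Sarnak--Xue exponent \cite{SX}, which would have $n+2$ in place of $n$.\\

The diophantine arguments of \cite{BM,Ma2,To} show that the Hecke elements which almost fix a point lie on a proper algebraic subset. This requires very short amplifiers. We use only that elements of $B$ of bounded height are well separated. With the right notion of height this counts Hecke returns efficiently in small balls. For larger balls we obtain an essentially optimal count from the Jacquet--Langlands correspondence and Rankin--Selberg theory. Both counts are proved in Section \ref{sec4}. They are matched against the decay of spherical functions (Section \ref{sec2}): the first count handles the elements near the most singular strata, and the second handles all others. Finally, we amplify with a high power of a short sum over primes, so that no bound towards the Ramanujan conjecture is needed.

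Both counts use that $B$ is a division algebra, and we make no claim for $SL_n(\mathbb Z)$. All implied constants may depend on $X$ and on $\eps$, whose value may change from line to line.

\section{Spherical functions}\label{sec2}

Let $\fa=\{\xi\in\RR^n:\sum\xi_i=0\}$, identified with its dual, and let $W=S_n$. Let $\varphi_\nu$ be the spherical function with parameter $\nu$. For $\nu$ in a regular cone, sharp bounds were proved by Marshall \cite{Ma1}. We need a bound that is uniform near the walls in both variables. It comes from a differential equation along rays, an idea used for the Dunkl kernel in \cite{RJ} and recently in \cite{La,CLWW}.

\begin{lemma}\label{lem1}
For $\nu,\xi\in\fa$ and $t>0$ put
$$\ell(t)=\min_{w\in W}\#\{i<j:\ t\,|\nu_i-\nu_j|\,|\xi_{w(i)}-\xi_{w(j)}|\geq1\}.$$
Uniformly for $\nu\in\fa$ and $\xi$ in a bounded set,
$$\varphi_\nu(e^\xi)\ll\exp\Bigl(-\frac12\int_0^1\ell(t)\frac{dt}t\Bigr).$$
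\end{lemma}

\textbf{Proof.} By continuity we may assume that $\xi$ is regular. Let $\alpha$ run over the roots $2(e_i-e_j)$, $i<j$, with reflections $r_\alpha$, and put $\rho=\frac14\sum\alpha$. By Opdam \cite{Op} (see \cite[Sections 2 and 3.1]{Sc}) there is an analytic function $G$ on $\fa$ with $G(0)=1$ such that $\varphi_\nu(e^\xi)=|W|^{-1}\sum_wG(w\xi)$ and
$$\partial_vG(\xi)+\frac12\sum_\alpha\frac{\langle\alpha,v\rangle}{1-e^{-\langle\alpha,\xi\rangle}}\bigl(G(\xi)-G(r_\alpha\xi)\bigr)=\langle i\nu+\rho,v\rangle G(\xi)\qquad(v\in\fa).$$
Put $\Psi_w(t)=G(tw\xi)$, $\omega_w=\langle\nu,w\xi\rangle$ and $E=\sum_w|\Psi_w|^2$. For $0<t\leq1$ we obtain
\begin{equation}\label{ode}
t\Psi_w'=it\omega_w\Psi_w-\frac12\sum_\alpha(\Psi_w-\Psi_{r_\alpha w})+O(tE^{1/2}).
\end{equation}
Join $w$ and $w'=r_\alpha w$ by an edge $e$, oriented arbitrarily, and put $u_e=\Psi_w\overline{\Psi_{w'}}$ and $y_e=t(\omega_w-\omega_{w'})$. By the definition of $\ell$, each vertex meets at least $\ell(t)$ edges with $|y_e|\geq1$. From \eqref{ode},
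$$tE'=-\sum_e|\Psi_w-\Psi_{w'}|^2+O(tE),\qquad t(\Im u_e)'=y_e\Re u_e+O(E).$$

Let $\eta(y)=y/(C^2+y^2)$ and $\chi(y)=y\eta(y)\in[0,1]$. If the constant $C$ is large in terms of $n$, then
$$\tilde E=E-2\sum_e\eta(y_e)\Im u_e\asymp E .$$
Put $\delta(t)=t+\sum_e|\eta(y_e)|$, so that $\int_0^1\delta(t)\,dt/t\ll1$. Since $|y\eta'(y)|\leq|\eta(y)|$,
\begin{align*}
t\tilde E'&=-\sum_e\bigl(|\Psi_w-\Psi_{w'}|^2+2\chi(y_e)\Re u_e\bigr)+O(\delta E)\\
&\leq-\sum_e\chi(y_e)\bigl(|\Psi_w|^2+|\Psi_{w'}|^2\bigr)+O(\delta E).
\end{align*}
We have $\chi(y)=1+O(|\eta(y)|)$ for $|y|\geq1$, and $E=\tilde E(1+O(\delta))$. Hence $t\tilde E'\leq(-\ell(t)+O(\delta(t)))\tilde E$. As $\tilde E(0)=n!$, integration gives $E(1)\ll\exp(-\int_0^1\ell(t)\,dt/t)$. \qed\\

We construct a spectral projector, much as in \cite{Ma2}. Let $g$ be the Fourier transform of an even, real function in $C_c^\infty(\fa)$, normalized by $g(0)=1$. For $\mu\in\fa$ and a small constant $c>0$ put
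$$h_\mu(\nu)=4\Bigl(\sum_{w\in W}g\bigl(c(w\nu-\mu)\bigr)^2\Bigr)^2 .$$
For $\nu=\mu_j$ the inner sum is real, and each term is within $O(c)$ of its non-negative value at $\Re\mu_j$. Therefore
\begin{equation}\label{pos}
h_\mu(\mu_j)\geq0\ \text{ for all } j,\qquad h_\mu(\mu_j)\geq1\ \text{ if }\ \|\Re\mu_j-\mu\|\leq1 .
\end{equation}
By the Paley--Wiener theorem \cite{Ga}, the corresponding kernel $k_\mu(y,z)$ is supported in $\dist(y,z)\ll1$. Let $\xi=\xi(y,z)\in\fa$, with $\xi_1\geq\dots\geq\xi_n$, be the Cartan coordinate of $y$ relative to $z$. The Plancherel density is $O(D(\nu))$, so the inversion formula gives, for any $A>0$,
\begin{equation}\label{inv}
k_\mu(y,z)\ll_A\int_\fa D(\nu)\,|\varphi_\nu(e^\xi)|\,(1+\|\nu-\mu\|)^{-A}\,d\nu .
\end{equation}
In particular $k_\mu\ll D(\mu)$, and \eqref{pre} with $\mathcal H=\Gamma$ shows that
\begin{equation}\label{weyl}
\sum_{\|\Re\mu_j-\mu\|\leq1}|\phi_j(z)|^2\ll D(\mu).
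\end{equation}

Put $T=2+\|\mu\|$. We sort the bounded vectors $\xi$ into $O((\log T)^{n-1})$ \emph{classes}. A class is given by numbers $\delta_1,\dots,\delta_{n-1}\in\{0\}\cup\{2^l/T:l\geq0\}$. It consists of those $\xi$ for which $\xi_i-\xi_{i+1}$ lies in $[\delta_i,2\delta_i)$ if $\delta_i>0$, and in $[0,1/T)$ if $\delta_i=0$.

Given a class and $s\geq1$, cut $\{1,\dots,n\}$ into blocks at the $i$ with $\delta_i\geq1/s$. Let $b(s)$ be the number of cuts, and let $P(s)$ be the number of pairs $i<j$ in different blocks. Both are non-decreasing in $s$. Put $r(s)=n-1-b(s)$. The block sizes $n_l$ satisfy $\sum(n_l-1)=r(s)$, so
\begin{equation}\label{Pb}
P(s)\geq N-\frac{r(s)(r(s)+1)}2\geq\frac n2\,b(s).
\end{equation}

\begin{prop}\label{prop1}
Let $z\in\fh$ and $1\leq R\leq T^{1/2}$. Let $\mathcal S$ be a family of points of $\fh$, with multiplicities. Suppose that every ball of radius $1/R$ meeting the support of $k_\mu(\cdot,z)$ contains at most $\kappa$ of them. Then each class contributes
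\begin{equation}\label{class}
\ll\kappa\,T^N\,\Theta(R),\qquad\Theta(R)=\Bigl(\frac T{R^2}\Bigr)^{-P(R)/2}\exp\Bigl(\int_1^Rb(s)\frac{ds}s\Bigr),
\end{equation}
to $\sum_{y\in\mathcal S}|k_\mu(y,z)|$. Moreover,
\begin{equation}\label{total}
\sum_{y\in\mathcal S}|k_\mu(y,z)|\ll\begin{cases}\kappa\,T^{N+\eps},&\text{if } R\leq T^{n/(2n+4)},\\ \kappa\,D(\mu)^{1+\eps},&\text{if } R\leq D(\mu)^{1/(13n^2)}.\end{cases}
\end{equation}
\end{prop}

\textbf{Proof.} Consider the points $y$ with $\xi(y,z)$ in a given class. In polar coordinates, their $1/R$-neighbourhood has volume
$$\ll\prod_i(\delta_i+R^{-1})\prod_{i<j}(\delta_i+\dots+\delta_{j-1}+R^{-1}).$$
Dividing by $R^{-d}$, we see that they are covered by
\begin{equation}\label{cover}
\ll\exp\Bigl(\int_1^R\bigl(P(s)+b(s)\bigr)\frac{ds}s\Bigr)
\end{equation}
balls of radius $1/R$.

Let $\nu\in\fa$ with $\|\nu\|\leq T$, and let $Q(u)$ be the number of pairs $i<j$ with $|\nu_i-\nu_j|<T/u$. Then $D(\nu)\asymp T^N\exp(-\int_1^TQ(u)\,du/u)$. For $s,u\geq1$ we have $\ell(su/T)\geq P(s)-Q(u)$. We use this with $s=\min(u,R)$ and $1\leq u\leq T/R$. Then $t=su/T$ runs from $1/T$ to $1$, and $dt/t$ equals $2\,du/u$ for $u<R$ and $du/u$ for $u>R$. Thus
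$$\int_0^1\ell(t)\frac{dt}t\geq2\int_1^RP(s)\frac{ds}s+P(R)\log\frac T{R^2}-2\int_1^TQ(u)\frac{du}u ,$$
and Lemma \ref{lem1} gives
$$D(\nu)|\varphi_\nu(e^\xi)|\ll T^N\Bigl(\frac T{R^2}\Bigr)^{-P(R)/2}\exp\Bigl(-\int_1^RP(s)\frac{ds}s\Bigr).$$
For $\|\nu\|>T$, the same argument with $\|\nu\|$ in place of $T$ gives this bound with an extra factor $(\|\nu\|/T)^N$. By \eqref{inv} the bound therefore holds for $k_\mu(y,z)$. Multiplying by \eqref{cover} proves \eqref{class}.

By \eqref{Pb} we have $\Theta(R)\leq(R^{2+4/n}/T)^{P(R)/2}$, which gives the first case of \eqref{total}.

For the second case we use the following observation. If two partitions of $\{1,\dots,n\}$ separate $P$ and $P^*$ pairs, respectively, then at least $PP^*/(3n^2)$ pairs are separated by both. Indeed, the union of a pair separated by the first and a pair separated by the second always contains a pair separated by both. A given pair lies in at most $2N+2(n-1)^2\leq3n^2$ such unions.

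Now order the coordinates of $\nu$, cut at all gaps $\geq u$, and let $P^*(u)$ be the number of separated pairs. Then $\log D(\nu)=\int_1^\infty P^*(u)\,du/u+O(1)$, and $\ell(t)\geq P(R)P^*(R/t)/(3n^2)$. Lemma \ref{lem1} and \eqref{inv} yield
$$k_\mu(y,z)\ll D(\mu)\bigl(D(\mu)R^{-N}\bigr)^{-P(R)/(6n^2)}\leq D(\mu)R^{-2P(R)} .$$
Since \eqref{cover} is $\ll R^{2P(R)}$ and $T\ll D(\mu)$, the claim follows. \qed

\section{Hecke operators}\label{sec3}

Let $\nr$ denote the absolute value of the reduced norm on $B$. By Eichler's theorem all left ideals of $\OO$ are principal, so $X$ is the full adelic quotient of $B^\times/\QQ^\times$ at maximal level. For $\gamma\in B^\times$ we define the \emph{height} by
$$\hgt(\gamma)=\nr(\alpha_0),\qquad\text{where}\quad I_\gamma=\{x\in\OO:x\gamma\in\OO\}=\OO\alpha_0 .$$
Thus $[\OO:I_\gamma]=\hgt(\gamma)^n$.

From now on all indices of Hecke operators are coprime to $\Delta$. Let $\OO(m)=\{\alpha\in\OO:\nr\alpha=m\}$ and
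$$T_m\phi(z)=m^{-\frac{n-1}2}\sum_{\alpha\in\Gamma\backslash\OO(m)}\phi(\alpha z),\qquad T_m\phi_j=A_j(m)\phi_j .$$
The function $A_j$ is multiplicative. We have $\sum_lA_j(p^l)x^l=\prod_{i=1}^n(1-\alpha_ix)^{-1}$, where the Satake parameters $\alpha_i$ have product $1$. The number of cosets in $\Gamma\backslash\OO(m)$ is the number of sublattices of $\mathbb Z^n$ of index $m$. We write it as $c(m)m^{n-1}$. Then $c$ is multiplicative, $1\leq c(m)\ll m^\eps$, and $c(p)\leq2$.

Put $\mathcal H(m,m')=\{\gamma\in B^\times:\hgt\gamma=m',\ \nr\gamma=m/m'\}$ and
$$S_{m,m'}\phi(z)=(mm')^{-\frac{n-1}2}\sum_{\gamma\in\Gamma\backslash\mathcal H(m,m')}\phi(\gamma z).$$
Up to the factor $(mm')^{-(n-1)/2}$, the value $T_mT_{m'}^*\phi(z)$ is the sum of $\phi(\alpha^{-1}\beta z)$ over $\alpha\in\OO(m')/\Gamma$ and $\beta\in\Gamma\backslash\OO(m)$. A coset $\Gamma\gamma$ with $\nr\gamma=m/m'$ occurs once for each left ideal $\OO\alpha\subseteq I_\gamma$ with $\nr\alpha=m'$. Writing $\alpha=\alpha_1\alpha_0$ and $l=\nr\alpha_1$, we find
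\begin{equation}\label{hecke}
T_mT_{m'}^*=\sum_{l\mid(m,m')}c(l)\,S_{m/l,m'/l}.
\end{equation}
So $S_{m,m'}$ acts on $\phi_j$ by a scalar $s_j(m,m')$. The function $s_j(m)=s_j(m,m)$ is real and multiplicative, and
\begin{equation}\label{sp}
s_j(p)=|A_j(p)|^2-c(p)\geq-2 .
\end{equation}

We also need the power sum inequality
\begin{equation}\label{turan}
\|\alpha_j(p)\|^k\ll_n\sum_{l=k}^{k+n-1}|A_j(p^l)|\qquad(k\geq0),
\end{equation}
of the kind used in \cite{Bl2}. To prove it, let $\alpha_1$ have maximal modulus, so that $|\alpha_1|\geq1$. Then compare the coefficients of $x^{k+n-1}$ in $(1-\alpha_1x)^{-1}=\prod_{i\geq2}(1-\alpha_ix)\sum_lA_j(p^l)x^l$.

\begin{lemma}\label{lem2}
To each $\phi_j$ one can attach a divisor $k_j$ of $n$ such that, for $M,U\geq1$ and $z\in X$,
$$\sum_{m\leq M}|A_j(m)|^2\ll M^{k_j+\eps}(1+\|\mu_j\|)^\eps,\qquad\sum_{\substack{\|\mu_j\|\leq U\\ k_j=k}}|\phi_j(z)|^2\ll U^{d-\frac{(k-1)(n+2)}2}.$$
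\end{lemma}

\textbf{Proof.} By the global Jacquet--Langlands correspondence \cite{Ba}, the parameters of $\phi_j$ at $\infty$ and at all $p\nmid\Delta$ are those of a discrete automorphic representation of $GL(n)$. By \cite{MW}, this is the Langlands quotient of
$$\pi|\cdot|^{\frac{k-1}2}\times\pi|\cdot|^{\frac{k-3}2}\times\dots\times\pi|\cdot|^{\frac{1-k}2}$$
for some $k=k_j$ dividing $n$ and some unitary cuspidal $\pi$ on $GL(n/k)$.

At $p\mid\Delta$ our representation of $B_p^\times$ has an $\OO_p^\times$-fixed vector. So it is a subquotient of a representation induced from unramified characters of the minimal Levi subgroup. The local correspondence is compatible with parabolic induction, so $\pi_p$ has unramified cuspidal support, and its conductor divides $p^n$. The analytic conductor $C(\pi)$ is therefore $\ll(1+\|\mu_j\|)^n$.

By \cite[Theorem 2]{Li}, the coefficients of $L(s,\pi)$ satisfy $\sum_{m\leq x}|\lambda_\pi(m)|^2\ll x^{1+\eps}C(\pi)^\eps$. The first bound follows, since
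$$|A_j(m)|^2\ll m^{k-1+\eps}\sum_{m_1\cdots m_k=m}|\lambda_\pi(m_1)\cdots\lambda_\pi(m_k)|^2 .$$

The coordinates of $\Re\mu_j$ fall into $n/k$ groups of $k$ equal numbers. The vectors $\mu$ of this shape with $\|\mu\|\leq U$ are covered by $O(U^{n/k-1})$ unit balls, and on these $D(\mu)\ll U^{N-n(k-1)/2}$. By \eqref{weyl}, the second sum is $\ll U^{d-n(k-1)/2-(n-n/k)}$. Finally $n-n/k\geq k-1$. \qed

\section{Hecke returns}\label{sec4}

\begin{prop}\label{prop2}
Let $x,y$ lie in a fixed compact subset of $\fh$. For $M\geq1$ and $0<\delta\leq1$ let
$$\mathcal N(m,m';\delta)=\#\{\gamma\in\mathcal H(m,m'):\dist(\gamma x,y)\leq\delta\}.$$
If $\delta\leq M^{-2/n}$, then
\begin{equation}\label{small}
\sum_{m\leq M}\mathcal N(m,m;\delta)\ll M^{n-1},\qquad\sum_{\substack{m,m'\leq M\\ m\asymp m'}}\mathcal N(m,m';\delta)\ll M^{n-1+\frac2n}.
\end{equation}
For all $\delta$,
\begin{equation}\label{big}
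\sum_{m\leq M}\mathcal N(m,m;\delta)\ll M^\eps\bigl(M^n+M^{2n-1}\delta^d\bigr).
\end{equation}
\end{prop}

\textbf{Remark 1.} The set $\Gamma\backslash\mathcal H(m,m)$ has $m^{2n-2+o(1)}$ elements. So \eqref{big} allows, for each $m$, the expected volume term and the square root of the degree. It is a bound of Sarnak--Xue type at every pair of points, on average over $m$.\\

\textbf{Proof.} Let $\gamma\neq\gamma'$ have height at most $M$. The lattice $I_\gamma\cap I_{\gamma'}$ has index at most $M^{2n}$ in $\OO$, and right multiplication by $\gamma-\gamma'$ maps it into $\OO$. This map has absolute determinant $\nr(\gamma-\gamma')^n$, which is non-zero because $B$ is a division algebra. Hence $\nr(\gamma-\gamma')\geq M^{-2}$, and in $M_n(\RR)$ we have
$$\|\gamma-\gamma'\|\gg M^{-2/n}.$$

Let $g_x,g_y\in SL_n(\RR)$ represent $x,y$. The elements counted by the first sum in \eqref{small} lie within $O(M^{-2/n})$ of the $N$-dimensional manifold $g_yO_ng_x^{-1}$. They are covered by $O(M^{2N/n})=O(M^{n-1})$ balls of radius $M^{-2/n}$, and each ball contains $O(1)$ of them. For the second sum we must also allow a scalar factor of size $\asymp1$, which adds one dimension. This proves \eqref{small}.

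In proving \eqref{big} we may assume $\delta\geq M^{-2/(n+2)}$, by monotonicity. Fix a smooth $F\geq0$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and take the kernel $F(\dist(x,y)/\delta)$. Applying the Laplacian repeatedly and using $|\varphi_{\mu_j}|\leq1$, we see that its transform at $\mu_j$ is $\ll_A\delta^d(1+\delta\|\mu_j\|)^{-A}$. All coefficients in \eqref{hecke} are non-negative. So \eqref{pre} bounds the left hand side of \eqref{big} by
$$\ll M^{n-1}\delta^d\sum_j\frac{|\phi_j(x)|^2+|\phi_j(y)|^2}{(1+\delta\|\mu_j\|)^A}\sum_{m\leq M}|A_j(m)|^2 .$$
By Lemma \ref{lem2} this is
$$\ll M^{n+\eps}\sum_{k\mid n}\bigl(M\delta^{\frac{n+2}2}\bigr)^{k-1}\ll M^{2n-1+\eps}\delta^d .$$
This completes the proof. \qed

\section{The geometric side}\label{sec5}

Fix $z\in X$ and $\mu\in\fa$, and put $T=2+\|\mu\|$ as before. For a function $j\mapsto F_j$ on the spectrum write
$$\EE[F]=\sum_jh_\mu(\mu_j)|\phi_j(z)|^2F_j .$$
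By \eqref{pos} this functional is positive.

\begin{prop}\label{prop3}
Let $(V,H_0,H)$ be one of the two triples
\begin{equation}\label{triples}
\Bigl(T^N,\ T^{\frac{n^2}{4n+8}},\ T^{\frac N{2n-1}}\Bigr),\qquad\Bigl(D(\mu),\ D(\mu)^{\frac1{26n}},\ D(\mu)^{\frac1{26n}}\Bigr).
\end{equation}
Then, uniformly in $z$ and for large $T$,
\begin{align}
\sum_{m\leq H_0}\bigl|\EE[s(m)]\bigr|&\ll V^{1+\eps},\label{E1}\\
\sum_{m\leq H}\bigl|\EE[s(m)]\bigr|&\ll V^{1+\eps}H^{1/2},\label{E2}\\
\sum_{\substack{m,m'\leq M\\ m\asymp m'}}\bigl|\EE[A(m)\overline{A(m')}]\bigr|&\ll V^{1+\eps}M\qquad(1\leq M\leq H_0).\label{E3}
\end{align}
\end{prop}

\textbf{Proof.} By \eqref{pre},
\begin{equation}\label{dyadic}
\sum_{M/2<m\leq M}\bigl|\EE[s(m)]\bigr|\ll M^{1-n}\sum_{m\leq M}\ \sum_{\gamma\in\mathcal H(m,m)}|k_\mu(\gamma z,z)| .
\end{equation}
Put $\varrho=M^{2/n}$. By \eqref{small}, Proposition \ref{prop1} applies to the points $\gamma z$ with $R=\varrho$ and $\kappa\ll M^{n-1}$. For $M\leq H_0$ we may use \eqref{total}, and \eqref{E1} follows.

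In the same way, the second bound in \eqref{small} shows that the sum of $|\EE[s(m,m')]|$ over $m,m'\leq M\leq H_0$ with $m\asymp m'$ is $\ll V^{1+\eps}M^{2/n}$. By \eqref{hecke}, the left hand side of \eqref{E3} is then
$$\ll V^{1+\eps}\sum_{l\leq M}c(l)(M/l)^{2/n}\ll V^{1+\eps}M .$$

For the second triple, \eqref{E2} is contained in \eqref{E1}. For the first triple, it suffices to show that each class contributes $\ll T^{N+\eps}M^{1/2}=T^{N+\eps}\varrho^{n/4}$ to \eqref{dyadic} whenever $M\leq H$. Put $\varrho'=M^{2/(n+2)}=\varrho^{n/(n+2)}$. The condition $M\leq H$ gives
\begin{equation}\label{ranges}
T/\varrho^2\geq\varrho^{\frac1{n-1}},\qquad T/\varrho'^2\geq\varrho^{\frac{5n-2}{(n-1)(n+2)}} .
\end{equation}
For a given class write $r=r(\varrho)$ and $r'=r(\varrho')$, so that $0\leq r\leq r'\leq n-1$.\\

\emph{Case 1: $5r'\leq4n-8$.} We use \eqref{class} with $R=\varrho'$. By \eqref{big} we may take $\kappa\ll M^{n+\eps}$, so the class contributes $\ll T^{N+\eps}M\,\Theta(\varrho')$. By \eqref{Pb} and \eqref{ranges} we have $M\Theta(\varrho')\leq\varrho^\theta$, where
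\begin{align*}
\theta&=\frac n2+\frac{n(n-1-r')}{n+2}-\frac{5n-2}{2(n-1)(n+2)}\Bigl(N-\frac{r'(r'+1)}2\Bigr)\\
&=\frac n4-\frac{r'}{n+2}\Bigl(n-\frac{(5n-2)(r'+1)}{4(n-1)}\Bigr).
\end{align*}
Here $r'+1\leq(4n-3)/5$, and $(5n-2)(4n-3)\leq20n(n-1)$ for $n\geq2$. Hence $\theta\leq n/4$.\\

\emph{Case 2: $5r'\geq4n-7$.} We use \eqref{class} with $R=\varrho$ and $\kappa\ll M^{n-1}$, so the class contributes $\ll T^N\Theta(\varrho)$. We have $b(s)\leq n-1-r'$ for $s\leq\varrho'$, and $b(s)\leq n-1-r$ for $s\leq\varrho$. By \eqref{Pb} and \eqref{ranges}, $\Theta(\varrho)\leq\varrho^{n/4+\psi(r)}$, where
$$\psi(r)=\frac n2-1+\frac{r(r+1)}{4(n-1)}-\frac{nr'+2r}{n+2}.$$
As $\psi$ is convex, it is enough to check that $\psi\leq0$ at $0$ and at $r'$.

The inequality $\psi(0)\leq0$ says that $2nr'\geq n^2-4$. It holds because $2n(4n-7)-5(n^2-4)=3n^2-14n+20>0$.

Next, $r'\leq n-1$ gives $\psi(r')\leq(2n-3-3r')/4$. For $n\geq3$ this is $\leq0$, because $3(4n-7)\geq5(2n-3)$. For $n=2$ it is $\leq0$ because $r'=1$. \qed\\

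\textbf{Remark 2.} About $H^{2n-1}$ elements $\gamma$ with $\nr\gamma=1$ and $\hgt\gamma\asymp H$ move $z$ by a bounded distance. For regular $\mu$ the typical size of $k_\mu$ is $T^{N/2}$. So the generic elements alone contribute about $T^{N/2}H^n$ to the right hand side of \eqref{dyadic}. This equals $T^NH^{1/2}$ exactly when $H=T^{N/(2n-1)}$. A longer range in \eqref{E2} would therefore require cancellation between different $\gamma$.

\section{Proofs of the Theorems}

We prove \textbf{Theorems \ref{thm1} and \ref{thm2}} together. We may assume that $\lambda$ is large and that $\phi=\phi_0$ belongs to our basis. Take $\mu=\Re\mu_0$ and let $(V,H_0,H)$ be either triple in \eqref{triples}. In both cases $H_0\geq H^{3/4}$; for the first triple this amounts to $(n-2)(n-3)\geq0$. We claim that
\begin{equation}\label{goal}
|\phi(z)|^2\ll V^{1+\eps}H^{-1/2}.
\end{equation}
The first triple then gives $|\phi(z)|^2\ll T^{N(1-\frac1{4n-2})+\eps}$, which is Theorem \ref{thm1}. The second gives $|\phi(z)|^2\ll D(\mu)^{1-\frac1{52n}+\eps}$, which implies Theorem \ref{thm2}.

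Fix a large integer $J\geq n$, on which implied constants may depend, and put $L=H^{1/(2J+n)}$. Then $L^{J+n}\leq H_0$. By \eqref{sp}, every prime $p\nmid\Delta$ satisfies $|A_0(p)|\geq1/2$ or $s_0(p)\leq-3/4$. This is the analogue of the dichotomy in \cite{IS}. So there is a set $\mathcal P$ of $\gg L/\log L$ primes in $[L/2,L]$ on which the same alternative holds throughout.\\

Suppose first that $|A_0(p)|\geq1/2$ on $\mathcal P$. Let
$$F_j=\sum_m\frac{\overline{A_0(m)}}{|A_0(m)|}A_j(m),$$
where $m$ runs over the products of $J$ distinct primes from $\mathcal P$. Then $F_0\gg L^{J-\eps}$. By \eqref{pos} and \eqref{E3},
$$|\phi(z)|^2F_0^2\leq\EE[|F|^2]\ll V^{1+\eps}L^J .$$
Hence $|\phi(z)|^2\ll V^{1+\eps}L^{-J}$.\\

Suppose now that $s_0(p)\leq-3/4$ on $\mathcal P$. We drop the index $j$ and put
$$Y=\sum_{p\in\mathcal P}s(p),\qquad U=\sum_{p\in\mathcal P}s(p)^2,\qquad Z=\max_{p\in\mathcal P}|s(p)|,\qquad\Sigma=(2J)!\sum_ms(m).$$
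Here $m$ runs over the products of $2J$ distinct primes from $\mathcal P$. Thus $\Sigma/(2J)!$ is an elementary symmetric function of the real numbers $s(p)$. Their $i$-th power sum is at most $U^{i/2}$ in absolute value for $i\geq2$. Newton's identities therefore give
$$\Sigma=Y^{2J}+O\Bigl(\sum_{i=2}^{2J}|Y|^{2J-i}U^{i/2}\Bigr),$$
and so $Y^{2J}\leq2\Sigma+O(U^J)$ by Young's inequality. By \eqref{sp} we have $|s(p)|\leq s(p)+4$, whence $U\leq Z(|Y|+4L)$. A second use of Young's inequality shows that, on the whole spectrum,
\begin{equation}\label{newton}
Y^{2J}\leq4\Sigma+O\bigl(Z^{2J}+L^JZ^J\bigr).
\end{equation}

We apply $\EE$ to each term. Since $L^{2J}\leq H$, we have $\EE[\Sigma]\ll V^{1+\eps}H^{1/2}$ by \eqref{E2}. Next, $|s(p)|\ll\|\alpha(p)\|^2$. So \eqref{turan} and \eqref{hecke} give, for $k\in\{J,2J\}$,
$$\EE[Z^k]\ll\sum_{p\in\mathcal P}\sum_{l=k}^{k+n-1}\EE\bigl[|A(p^l)|^2\bigr]\ll L^{1+\eps}\sum_{m\leq L^{k+n}}\bigl|\EE[s(m)]\bigr| .$$
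We use \eqref{E2} for $k=2J$ and \eqref{E1} for $k=J$. Then \eqref{newton} yields
$$\EE[Y^{2J}]\ll V^{1+\eps}L\,(H^{1/2}+L^J)\ll V^{1+\eps}L^{J+\frac n2+1}.$$
On the other hand $|Y_0|\gg L/\log L$. By \eqref{pos}, $|\phi(z)|^2\ll V^{1+\eps}L^{-J+\frac n2+1}$.

In both cases we have shown that $|\phi(z)|^2\ll V^{1+\eps}H^{-\frac12+\frac{n+1}{2J+n}}$. Since $J$ is arbitrary, \eqref{goal} follows. \qed\\

Finally we prove \textbf{Theorem \ref{thm3}}. Let $c>0$ be small. Choose a smooth kernel $f\geq0$ that depends only on the distance, has integral $1$, is $O(T^d)$, and is supported in $\dist\leq c/T$. Its transform is real on the spectrum. It is at least $1/2$ when $\|\mu_j\|\leq T$, because $\varphi_{\mu_j}(e^\xi)=1+O(T\|\xi\|)$. Hence $k=4f*f$ has transform $h(\mu_j)\geq0$, with $h(\mu_j)\geq1$ for $\|\mu_j\|\leq T$. Also $k\ll T^d$, and $k$ is supported in $\dist\leq1/T$.

Define $\EE$ with this $h$. For $M\leq T^{n/2}$ we have $1/T\leq M^{-2/n}$. So \eqref{pre} and \eqref{small}, applied in dyadic ranges, give
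$$\sum_{m\leq M}\bigl|\EE[s(m)]\bigr|\ll T^{d+\eps},\qquad\sum_{\substack{m,m'\leq M\\ m\asymp m'}}\bigl|\EE[s(m,m')]\bigr|\ll T^{d}M^{2/n}.$$

For (b), split the sum over $m$ into dyadic ranges and open the square. Then use \eqref{hecke} and the second bound, as in the proof of \eqref{E3}.

For (a), the first bound and \eqref{hecke} give $\EE[|A(m)|^2]\ll T^{d+\eps}$ for each $m\leq T^{n/2}$. We may assume that $T$ is large in terms of $p$. We may also assume $\sigma\leq(n-1)/2$, since otherwise the sum is empty. Choose $k$ with $p^{k+n-1}\leq T^{n/2}<p^{k+n}$. By \eqref{turan},
$$p^{2k\sigma}\sum_{\substack{\|\mu_j\|\leq T\\ \|\alpha_j(p)\|\geq p^\sigma}}|\phi_j(z)|^2\ll\sum_{l=k}^{k+n-1}\EE\bigl[|A(p^l)|^2\bigr]\ll T^{d+\eps}.$$
As $p^{2k\sigma}\gg_pT^{n\sigma}$, the proof is complete. \qed

\begin{thebibliography}{BHMM}

\bibitem[Ba]{Ba} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. \textbf{172} (2008), 383--438.

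\bibitem[Bl1]{Bl1} V. Blomer, \emph{Applications of the Kuznetsov formula on $GL(3)$}, Invent. Math. \textbf{194} (2013), 673--729.

\bibitem[Bl2]{Bl2} V. Blomer, \emph{Density theorems for $GL(n)$}, arXiv:1906.07459.

\bibitem[BHMM]{BHMM} V. Blomer, G. Harcos, P. Maga, D. Mili\'cevi\'c, \emph{The non-spherical sup-norm problem for $GL(n)$ and generalized spherical functions}, arXiv:2609.19121.

\bibitem[BM]{BM} V. Blomer, P. Maga, \emph{Subconvexity for sup-norms of automorphic forms on $PGL(n)$}, arXiv:1405.6691.

\bibitem[CLWW]{CLWW} D.-C. Chang, J. Li, C. Wen, L. Wu, \emph{Non-radial Dunkl multipliers at the $L^2$-Sobolev threshold}, arXiv:2609.14298.

\bibitem[Ga]{Ga} R. Gangolli, \emph{On the Plancherel formula and the Paley--Wiener theorem for spherical functions on semisimple Lie groups}, Ann. of Math. \textbf{93} (1971), 150--165.

\bibitem[Gi]{Gi} N. Gillman, \emph{Explicit subconvexity savings for sup-norms of cusp forms on $PGL_n(\RR)$}, arXiv:1904.12554.

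\bibitem[HNRR]{HNRR} R. Holowinsky, K. Nowland, G. Ricotta, E. Royer, \emph{On the sup-norm of $SL(3)$ Hecke--Maass cusp forms}, arXiv:1404.3622.

\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. \textbf{141} (1995), 301--320.

\bibitem[La]{La} L. Langen, \emph{Uniform bounds on the Dunkl kernel}, arXiv:2607.02176.

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010), 727--755.

\bibitem[Ma1]{Ma1} S. Marshall, \emph{$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions}, J. Eur. Math. Soc. \textbf{18} (2016), 1437--1493.

\bibitem[Ma2]{Ma2} S. Marshall, \emph{Upper bounds for Maass forms on semisimple groups}, arXiv:1405.7033.

\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.

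\bibitem[Op]{Op} E. Opdam, \emph{Harmonic analysis for certain representations of graded Hecke algebras}, Acta Math. \textbf{175} (1995), 75--121.

\bibitem[RJ]{RJ} M. R\"osler, M. de Jeu, \emph{Asymptotic analysis for the Dunkl kernel}, J. Approx. Theory \textbf{119} (2002), 110--126.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Letter to Morawetz}, 2004.

\bibitem[SX]{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[Sc]{Sc} B. Schapira, \emph{Contributions to the hypergeometric function theory of Heckman and Opdam: sharp estimates, Schwartz space, heat kernel}, arXiv:math/0605045.

\bibitem[To]{To} R. Toma, \emph{Hybrid bounds for the sup-norm of automorphic forms in higher rank}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\end{thebibliography}

\end{document}
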